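\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title{Reconstructing Strings from Traces\\ with Unknown Deletion Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider trace reconstruction when each bit has its own deletion probability. These probabilities are chosen by an adversary who knows the $n$-bit string, and they are hidden from the algorithm. We prove that $\exp(n^{o(1)})$ traces suffice whenever the probabilities are bounded away from $1$. The same bound holds for unknown mixing finite-state channels, which can delete bits in bursts. Earlier subexponential bounds for position-dependent probabilities required them to be known and to satisfy a regularity condition. Our proof uses harmonic measure to extrapolate from the observed channel to a channel with no deletions, together with a multiscale construction of statistics that survive this extrapolation.
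\end{abstract}

\section{Introduction}

In \emph{trace reconstruction}, an unknown string $x\in\{0,1\}^n$ is sent repeatedly through a channel that deletes some of its bits. Each output is called a \emph{trace}, and the task is to recover $x$ from few independent traces. Almost all work on the problem assumes that bits are deleted independently, with one probability that the algorithm knows. Under this assumption, quasipolynomially many traces are now known to suffice~\cite{BVW26}.

The assumption is restrictive. In DNA data storage, error rates vary along a strand, depend on the neighboring symbols, and are known only roughly. Hartung, Holden, and Peres~\cite{HHP18} began the study of deletion probabilities that vary with the position. They proved a subexponential bound for known sequences of probabilities that satisfy a regularity condition, which leaves open the case of a general sequence. We resolve this case, and we do so without knowledge of the probabilities.

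We work with two deletion models. In each, the channel is chosen by an adversary who knows $x$, and the same channel generates all traces. The algorithm is told only $n$ and the parameter $p$ or $\delta$ of the model.

\begin{itemize}
\item \textbf{Independent model:} Bit $i$ is retained with probability $p_i\in[p,1]$, independently of the other bits.
\item \textbf{Finite-state model:} The channel has a hidden state in a finite set of any size, with an arbitrary initial law. If it reaches bit $i$ in state $\sigma$, then it retains the bit and moves to state $\tau$ with probability $A_i(\sigma,\tau)$, and it deletes the bit and moves to $\tau$ with probability $B_i(\sigma,\tau)$. For all $i,\sigma,\sigma',\tau$ we require
\begin{equation}\label{eq:mixing}
\sum_{\tau'}A_i(\sigma,\tau')\ge\delta,\qquad A_i(\sigma,\tau)\ge\delta A_i(\sigma',\tau),\qquad B_i(\sigma,\tau)\ge\delta B_i(\sigma',\tau).
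\end{equation}
\end{itemize}

Since the adversary sees $x$, the first model includes rates that depend on the letter, on the context, or on the length of the current run. The second includes Markov and hidden Markov deletion processes whose transition and retention probabilities are bounded away from $0$ and $1$.

\subsection{Related Work}

\subsubsection*{Previous results for a single known deletion probability}

The problem was posed in this form by Batu, Kannan, Khanna, and McGregor~\cite{BKKM04}. For a constant deletion probability, De, O'Donnell, and Servedio~\cite{DOS17} and Nazarov and Peres~\cite{NP17} proved that $\exp(O(n^{1/3}))$ traces suffice, and Chase~\cite{Cha21} improved this to $\exp(\widetilde O(n^{1/5}))$. Burudgunte, Valiant, and Wang~\cite{BVW26} then obtained $\exp(p^{-7/3}(\log n)^{O(1)})$, where $p$ is the retention probability. Later preprints give $\exp(O((\log n)^3(\log\log n)^6))$ traces for constant $p$~\cite{Ope26a}, a quasipolynomial-time algorithm~\cite{Ope26b}, and a lower bound of $n^{\Omega(\log\log n)}$~\cite{Ope26c}. The lower bound applies to both of our models.

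The upper bounds do not carry over. For example, the proof in~\cite{BVW26} splits one trace into several independent traces and deconvolves by a binomial distribution. Both steps use that all bits share one retention probability.

\subsubsection*{Other deletion channels}

Hartung, Holden, and Peres~\cite{HHP18} proved the bound $\exp(O(n^{1/3}))$ in two settings. In the first, the probabilities depend on the position, are known, and obey a weak monotonicity or periodicity condition. In the second, they may be unknown but depend only on the letter. Cheraghchi, Downs, Ribeiro, and Veliche~\cite{CDRV22} proved the same bound for a broad class of known memoryless channels that treat all positions alike. For a general sequence $(p_i)$, even a known one, we are aware of no earlier bound better than $\exp(O(n))$, which comes from waiting for a trace with no deletions.

\subsubsection*{Origins of the techniques}

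Our starting point is the analysis of spiders by Davies, R\'acz, and Rashtchian~\cite{DRR19}, which builds on~\cite{BE97,HHP18}. They choose an \emph{anchor} point at which a generating function can be evaluated almost exactly. They surround it by a region where the function is bounded, and use harmonic measure to carry a lower bound from the anchor to points that traces can estimate. We use this argument twice, with different anchors.

Extrapolating in the deletion probability has been used for a single known rate in population recovery~\cite{MS13} and for subword counts~\cite{CDLSS21}. Continuing a normalized partition function through a zero-free region is standard in approximate counting~\cite{Bar16}, and Section~\ref{sec:markov} is an elementary case of the complex perturbation theory of positive operators~\cite{Rug10}.

Section~\ref{sec:separate} follows the scheme of~\cite{BVW26}. From that paper we take the induction on scales around the first discrepancy, the observation that a sequence with an abrupt start has few small Fourier coefficients, and the use of low-order correlations to recover phases. We apply this scheme to the strings themselves, with no channel present, and we replace its linearity test by a chain of four-point relations.

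\subsection{Our Results}

Throughout, $n\ge2$, logarithms are natural, and \emph{with high probability} means with probability at least $1-e^{-n}$, for every string and every channel of the model.

\subsubsection{Independent deletions}

\begin{theorem}\label{thm:indep}
There is an absolute constant $C$ such that, in the independent model with parameter $p\in(0,1]$, the string can be reconstructed with high probability from $\exp\big(p^{-1}e^{C\sqrt{\log n}}\big)$ traces.
\end{theorem}

For constant $p$ this is $\exp(n^{o(1)})$. It therefore improves on the bounds of~\cite{HHP18} even in the cases treated there. In the special case of a single known constant rate it is weaker than the quasipolynomial bounds above. We bound only the number of traces, and make no claim about running time.

\subsubsection{Deletions with memory}

\begin{theorem}\label{thm:markov}
There is an absolute constant $C$, and for each $\delta\in(0,1]$ a constant $C_\delta$, such that in the finite-state model with parameter $\delta$ the string can be reconstructed with high probability from $\exp\big(C_\delta\, e^{C\sqrt{\log n}}\big)$ traces.
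\end{theorem}

Some mixing assumption is necessary. Remark~\ref{rem:mixing} shows that $2^{\Omega(n)}$ traces are needed if we only assume that each bit, given the fate of all the others, is retained with probability between $1/3$ and $1/2$.

\subsubsection{Separating strings}

Both theorems rest on a statement about strings in which no channel appears. It concerns subsequence counts in which every gap is discounted geometrically.

\begin{definition}\label{def:chain}
A \emph{chain function of order $m\ge0$} is given by weights $z_0,\dots,z_m\in[0,1]$ and marks $c_1,\dots,c_m:\{0,1\}\to[0,1]$. Its value on a string $w$ of length $t\ge0$ is
\[
\varphi(w)=\sum_{0=i_0<i_1<\dots<i_m<i_{m+1}=t+1}\ \prod_{l=1}^m c_l(w_{i_l})\prod_{l=0}^m z_l^{\,i_{l+1}-i_l-1},
\]
where $0^0=1$.
\end{definition}

\begin{theorem}\label{thm:separate}
There is an absolute constant $C$ such that, with $\Lambda=e^{C\sqrt{\log n}}$, any two distinct strings $x,y\in\{0,1\}^n$ satisfy $|\varphi(x)-\varphi(y)|\ge e^{-\Lambda}$ for some chain function $\varphi$ of order at most $\Lambda$.
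\end{theorem}

\subsection{Overview of the Reconstruction Algorithm}

The length of a trace $Y$ reveals the number of deletions. For a statistic $\varphi$, consider
\begin{equation}\label{eq:F}
F(v)=\frac{H(v)}{G(v)},\qquad H(v)=\E\big[v^{\,n-|Y|}\varphi(Y)\big],\qquad G(v)=\E\big[v^{\,n-|Y|}\big].
\end{equation}
In the independent model and for $v>0$, this is the mean of $\varphi$ after the odds of every deletion have been multiplied by $v$. In both models $F(0)=\varphi(x)$, whatever the channel is. So $v=0$ is an anchor that does not depend on the unknown parameters. In the usual variable $w=1/v$, which weights the surviving bits, this anchor lies at infinity. The anchors of~\cite{DRR19} have to stay inside the unit disc, because their generating function is exponentially large outside it. Division by $G$ removes that growth.

Traces estimate $F$ on a disc of radius about $1/n$ around $v=1$. For a general statistic, $F$ can be exponentially large at non-real $v$, and nothing can be inferred about $F(0)$. For a chain function of order $m$, we show that $|F|\le2(2n)^m$ on a fixed neighborhood of $[0,1]$. Harmonic measure then carries information from the disc to the anchor, at the price of a factor $O(\log n)$ in the exponent.

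\subsection{Overview of Separation Techniques}

Suppose that some bounded function of a prefix takes different values on $x$ and $y$ shortly after their first discrepancy, and varies slowly at scale $1/h$. We construct another such function at scale $K/h$, as a product of at most four windowed Fourier coefficients of the first. The difference between the two values is raised to a constant power, which does not depend on $K$.

Fourier coefficients involve complex weights, which chain functions do not allow. Replacing them by real weights increases the order by a term that is polynomial in $K$. After $J$ steps the order is $e^{O(J)}K^{O(1)}\log n$, and we need $K^J\ge n$. The choice $J\approx\log K\approx\sqrt{\log n}$ gives Theorem~\ref{thm:separate}.

\subsection{Outline}

Section~\ref{sec:prelim} collects basic facts. Section~\ref{sec:indep} gives the algorithm and proves Theorem~\ref{thm:indep}, and Section~\ref{sec:markov} proves Theorem~\ref{thm:markov}. Both use Theorem~\ref{thm:separate}, which is proved in Section~\ref{sec:separate} and depends only on the preliminaries. Section~\ref{sec:conclusion} lists open questions.

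\section{Preliminaries}\label{sec:prelim}

\paragraph{Standard facts from complex analysis.}
We use the \emph{two-constants theorem} (see~\cite{GM05}). Let $\Phi$ be analytic on a bounded domain with $|\Phi|\le M$, and suppose that its boundary values have modulus at most $\eps\le M$ on a set of harmonic measure at least $\theta$, as seen from $v$. Then
\begin{equation}\label{eq:two}
|\Phi(v)|\le\eps^{\theta}M^{1-\theta}.
\end{equation}
In the annulus $r<|\omega|<1$, the inner circle has harmonic measure $\log|\omega|/\log r$ as seen from $\omega$. In the unit disc, harmonic measure from $\zeta$ has density $(1-|\zeta|^2)/(2\pi|e^{i\alpha}-\zeta|^2)$ with respect to $d\alpha$.

\subsection{Chain Function Preliminaries}

Given a chain function $\varphi$ of order $m$ and a bit $b$, let $W(b)$ be the matrix indexed by $\{0,\dots,m\}$ with entries $W(b)_{ll}=z_l$ and $W(b)_{l-1,l}=c_l(b)$, and zeros elsewhere. Then
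\begin{equation}\label{eq:matrix}
\varphi(w)=\big(W(w_1)\cdots W(w_t)\big)_{0m},\qquad 0\le\varphi(w)\le\binom tm .
\end{equation}

We say that a function $f$ on finite strings has \emph{cost at most $\Lambda$} if $f=\sum_j a_j\varphi_j$, where the $\varphi_j$ are chain functions of order at most $\Lambda$ and the complex coefficients satisfy $\sum_j|a_j|\le e^\Lambda$. Taking real or imaginary parts does not increase the cost. For $z\in\mathbb C$, define an operator by
\[
(E_zf)(w_1\cdots w_t)=\sum_{a=1}^{t}z^{a-1}f(w_1\cdots w_{t-a}).
\]
If $z\in[0,1]$, then $E_z$ maps a chain function of order $m$ to one of order $m+1$, by appending the mark $c_{m+1}\equiv1$ and the weight $z_{m+1}=z$. The next lemma is a weighted form of the infiltration product of Chen, Fox, and Lyndon~\cite{CFL58}.

\begin{lemma}\label{lem:product}
If $f$ and $f'$ have costs at most $\Lambda$ and $\Lambda'$, then $ff'$ has cost at most $3(\Lambda+\Lambda')$.
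\end{lemma}
\begin{proof}
Let $\varphi,\varphi'$ be chain functions of orders $m,m'$. By~\eqref{eq:matrix}, $\varphi(w)\varphi'(w)$ is the entry of $\prod_iW(w_i)\otimes W'(w_i)$ in row $(0,0)$ and column $(m,m')$. Expand this entry and group its terms by the sequence of distinct indices $(l,l')$ that they visit. Such a sequence is a lattice path with steps $(1,0)$, $(0,1)$, and $(1,1)$, so there are at most $3^{m+m'}$ of them. Each path contributes a chain function of order at most $m+m'$. Its weights are products $z_lz'_{l'}$, and its marks have the forms $c_{l+1}z'_{l'}$, $z_lc'_{l'+1}$, and $c_{l+1}c'_{l'+1}$. The lemma follows by linearity, since $1+\log3<3$.
\end{proof}

\section{Reconstructing Strings, Independent Model}\label{sec:indep}

In this section we describe one algorithm for both models and analyze it for independent deletions.

\subsection{The Reconstruction Algorithm}

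For each pair of distinct strings $u,u'\in\{0,1\}^n$, fix a chain function $\varphi_{u,u'}$ as in Theorem~\ref{thm:separate}, and let $m(u,u')\le\Lambda$ be its order. The \emph{tests} are the functions
\[
Y\mapsto\one\{|Y|=n-d\}\qquad\text{and}\qquad Y\mapsto n^{-m(u,u')}\varphi_{u,u'}(Y)\,\one\{|Y|=n-d\},
\]
for $0\le d\le n$ and all such pairs. There are at most $(n+1)(4^n+1)$ tests, and each takes values in $[0,1]$.

\begin{algorithm}[h]
\caption{Reconstructing strings, unknown deletion channel}\label{alg:main}
Set $T=\lceil10n/\eps^2\rceil$, with $\eps$ as in~\eqref{eq:eps}.\\
\textbf{Input:} independent traces $Y_1,\dots,Y_T$.
\begin{algorithmic}[1]
\State Compute the empirical mean of every test.
\State Find a string $\widehat x\in\{0,1\}^n$ and a channel of the model under which the expectation of every test is within $\eps/2$ of its empirical mean. If there are none, produce no output.
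\State \textbf{Output:} $\widehat x$.
\end{algorithmic}
\end{algorithm}

Let $\calD=\{v:|v-1|\le1/(4n)\}$. The following lemma isolates what we need from a deletion model.

\begin{lemma}\label{lem:reduction}
Let $\Omega$ be a domain containing $0$ and $\calD$, and let $\theta\in(0,1]$. Assume the following.
\begin{enumerate}
\item[(a)] For every string, every channel of the model, and every chain function of order $m$, the polynomial $G$ has no zeros in $\Omega$, and $|F|\le2(2n)^m$ on $\Omega$.
\item[(b)] Every bounded analytic $\Phi$ on $\Omega$ satisfies $|\Phi(0)|\le(\sup_{\calD}|\Phi|)^\theta(\sup_\Omega|\Phi|)^{1-\theta}$.
\end{enumerate}
Then Algorithm~\ref{alg:main} outputs $x$ with high probability when
\begin{equation}\label{eq:eps}
\eps=\big(80n\,e^{\Lambda}(2n)^{\Lambda}\big)^{-1/\theta}.
\end{equation}
It uses $\exp(O(\Lambda\log n/\theta))$ traces.
\end{lemma}
\begin{proof}
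By Hoeffding's inequality, each empirical mean is within $\eps/2$ of its expectation except with probability $2e^{-5n}$. With high probability this holds for all tests at once. In that case the true string and channel qualify in line~2, so the algorithm finds some string $\widehat x$ and some channel. Every test has expectations within $\eps$ of each other under the true pair and the pair found.

Suppose that $\widehat x\ne x$, and let $\varphi=\varphi_{x,\widehat x}$ have order $m$. Form $F,G,H$ as in~\eqref{eq:F} from the true pair, and $\widehat F,\widehat G,\widehat H$ from the pair found. For $v\in\calD$ and $0\le d\le n$ we have $|v^d-1|\le e^{1/4}-1<1/2$. Hence, on $\calD$,
\[
|G|,|\widehat G|\ge\tfrac12,\qquad|\widehat H|\le2n^m,\qquad|G-\widehat G|\le2(n+1)\eps,\qquad|H-\widehat H|\le2(n+1)\eps n^m .
\]
It follows that $\Phi=F-\widehat F$ satisfies $|\Phi|\le20(n+1)\eps n^m\le40\eps n^{m+1}$ on $\calD$. By (a), $|\Phi|\le4(2n)^m$ on $\Omega$.

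At $v=0$ only the outcome with no deletions contributes to $G$ and $H$, so $\Phi(0)=\varphi(x)-\varphi(\widehat x)$. Theorem~\ref{thm:separate} and (b) now give
\[
e^{-\Lambda}\le|\Phi(0)|\le40n(2n)^{\Lambda}\eps^\theta=e^{-\Lambda}/2,
\]
which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:indep} Concerning Independent Deletions}

Our region is the half-plane $\Omega=\{v:\Real v>-p/2\}$.

\begin{lemma}\label{lem:halfplane}
In the independent model, $G$ has no zeros in $\Omega$, and $|F|\le(2n)^m$ on $\Omega$ for every chain function of order $m$.
\end{lemma}
\begin{proof}
Write $q_i=1-p_i$. By independence and~\eqref{eq:matrix},
\[
G(v)=\prod_{i=1}^n(p_i+q_iv),\qquad F(v)=\bigg(\prod_{i=1}^n\frac{p_iW(x_i)+q_ivI}{p_i+q_iv}\bigg)_{0m}.
\]
For $v\in\Omega$ we have $\Real(q_iv)>-p_i/2$, and so $|p_i+q_iv|\ge p_i/2$. Thus $G(v)\ne0$, and the superdiagonal entries of each factor have modulus at most $2$. The diagonal entries have modulus at most $1$, because for $z\in[0,1]$,
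\[
|p_i+q_iv|^2-|p_iz+q_iv|^2=p_i(1-z)\big(p_i(1+z)+2\Real(q_iv)\big)\ge0 .
\]
The $(0,m)$ entry of the product is a sum of $\binom nm$ terms, each with exactly $m$ superdiagonal factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Lemma~\ref{lem:halfplane} gives condition (a) of Lemma~\ref{lem:reduction}. For (b), the map $\omega=(v-1)/(v+1+p)$ takes $\Omega$ onto the unit disc, and it sends $0$ to a point of modulus $1/(1+p)$. Since $v-1=(2+p)\omega/(1-\omega)$, the disc $|\omega|\le1/(16n)$ corresponds to a subset of $\calD$. Applying~\eqref{eq:two} in the annulus $1/(16n)<|\omega|<1$ gives (b) with
\[
\theta=\frac{\log(1+p)}{\log(16n)}\ge\frac{p}{2\log(16n)} .
\]
So $\exp(O(p^{-1}\Lambda\log^2n))$ traces suffice. The logarithms are absorbed by increasing $C$.
\end{proof}

\section{Reconstructing Strings, Finite-State Model}\label{sec:markov}

With memory, $G$ is no longer a product of scalars. We work in a thinner region, where a change of basis at each position restores a product structure.

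\subsection{Proof of Theorem~\ref{thm:markov} Concerning Deletions with Memory}

Set $\eta=\delta^8/2000$, and let $\Omega$ be the set of points at distance less than $\eta$ from $[0,1]$.

\begin{lemma}\label{lem:tube}
In the finite-state model, $G$ has no zeros in $\Omega$, and $|F|\le2(2n)^m$ on $\Omega$ for every chain function of order $m$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
If $n\le1/\eta$, we wait for a trace of length $n$, which takes a number of traces depending only on $\delta$. So assume $n>1/\eta$.

Lemma~\ref{lem:tube} gives condition (a) of Lemma~\ref{lem:reduction}. Let $\theta(v)$ be the harmonic measure of $\partial\calD$ in $\Omega\setminus\calD$, as seen from $v$. Comparison with the annulus $1/(4n)<|v-1|<\eta$ shows that $\theta(1-\eta/2)\ge\log2/\log n$. The function $\theta$ is positive and harmonic on the domain $\Omega\setminus\{|v-1|\le\eta/4\}$, which does not depend on $n$. By Harnack's inequality, $\theta(0)\ge c_\delta/\log n$ for some $c_\delta>0$. Now~\eqref{eq:two} gives condition (b), and $\exp(O(c_\delta^{-1}\Lambda\log^2n))$ traces suffice.
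\end{proof}

\subsection{Proof of Lemma~\ref{lem:tube}}

Let $\pi$ be the initial law, viewed as a row vector. Then $G(v)=\pi\prod_i(A_i+vB_i)\one$. Summing over the positions in $x$ of the $m$ marked bits gives
\begin{equation}\label{eq:Hsum}
H(v)=\sum_{1\le i_1<\dots<i_m\le n}\ \prod_{l=1}^mc_l(x_{i_l})\cdot\pi N_1\cdots N_n\one .
\end{equation}
Here $N_i=A_i$ if $i$ is marked, and $N_i=z_lA_i+vB_i$ if $i_l<i<i_{l+1}$, where $i_0=0$ and $i_{m+1}=n+1$. We will bound each product in~\eqref{eq:Hsum} by $2^{m+1}|G(v)|$.

For a vector $f$, let $\|f\|$ be its maximum norm and let $\osc f=\max_{\sigma,\sigma'}|f(\sigma)-f(\sigma')|$. For matrices, $\|\cdot\|$ is the largest absolute row sum. Fix $v_0\in[0,1]$ with $|v-v_0|<\eta$, and set
\[
\beta=\delta^4/100,\qquad\kappa=\eta/\delta^2=\beta\delta^2/20 .
\]

\subsubsection*{Normalizing at the real point}

Define $r_{n+1}=\one$ and $r_i=(A_i+v_0B_i)r_{i+1}$. By~\eqref{eq:mixing}, these vectors are positive, with
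\[
\min r_i\ge\delta\max r_i\qquad\text{and}\qquad\delta\min r_{i+1}\le r_i(\sigma)\le\max r_{i+1}.
\]
For a matrix $N$ at position $i$, write $N^\circ=\diag(r_i)^{-1}N\diag(r_{i+1})$. The matrix $P_i=(A_i+v_0B_i)^\circ$ is stochastic, and $P_i(\sigma,\tau)\ge\delta^2P_i(\sigma',\tau)$. Its rows therefore share a common part of mass $\delta^2$, and
\begin{equation}\label{eq:contract}
\osc(P_if)\le(1-\delta^2)\osc f .
\end{equation}
The row sums of $A_i^\circ$ lie in $[\delta^2,1]$, so $\|v_0B_i^\circ\|\le1-\delta^2$. Also $\|B_i^\circ\|\le\delta^{-2}$. Hence $(A_i+vB_i)^\circ=P_i+\mathcal E_i$ with $\|\mathcal E_i\|\le\kappa$.

\subsubsection*{Normalizing at the complex point}

Fix a state $\sigma_*$. Starting from $u_{n+1}=\one$, define scalars $\lambda_i$ and vectors $u_i$ by
\[
\lambda_iu_i=(P_i+\mathcal E_i)u_{i+1},\qquad u_i(\sigma_*)=1 .
\]
We claim that $|\lambda_i-1|\le2\beta$ and $\osc u_i\le\beta$. Suppose $\osc u_{i+1}\le\beta$. Then $\|u_{i+1}-\one\|\le\beta$, so $|\lambda_i-1|\le\beta+2\kappa\le2\beta$. By~\eqref{eq:contract},
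\[
\osc u_i\le\frac{(1-\delta^2)\beta+4\kappa}{1-2\beta}\le\beta,
\]
and the claim follows by downward induction.

Write $\widetilde N=\diag(\lambda_iu_i)^{-1}N^\circ\diag(u_{i+1})$. This multiplies each entry of $N^\circ$ by a number within $5\beta$ of $1$. Put $\widetilde P_i=\widetilde A_i+v\widetilde B_i$. Then
\begin{equation}\label{eq:tilde}
\widetilde P_i\one=\one,\qquad\|\widetilde P_i-P_i\|\le6\beta,\qquad\|v\widetilde B_i\|\le1-\delta^2/2,\qquad\|\widetilde A_i\|\le1+5\beta .
\end{equation}
The diagonal factors telescope, so any matrices $N_i$ satisfy
\begin{equation}\label{eq:telescope}
\pi N_1\cdots N_n\one=\Big(\prod_i\lambda_i\Big)\,\pi\diag(r_1)\diag(u_1)\,\widetilde N_1\cdots\widetilde N_n\one .
\end{equation}
Taking $N_i=A_i+vB_i$ gives $|G(v)|\ge(1-\beta)\,\pi r_1\prod_i|\lambda_i|>0$.

\subsubsection*{Completing the proof of Lemma~\ref{lem:tube}}

Consider the norm $\|f\|_*=\|f\|+\frac{\delta^2}{4}\osc f$. It satisfies $\|f\|\le\|f\|_*\le(1+\delta^2/2)\|f\|$. By~\eqref{eq:tilde}, the corresponding operator norms obey $\|v\widetilde B_i\|_*\le1$ and $\|\widetilde A_i\|_*\le2$. Since $\widetilde P_i-P_i$ annihilates constant vectors, we have $\|(\widetilde P_i-P_i)f\|\le6\beta\osc f$. Together with~\eqref{eq:contract}, this gives
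\[
\|\widetilde P_if\|_*\le\|f\|+\Big(6\beta+\frac{\delta^2}{4}(1-\delta^2+12\beta)\Big)\osc f\le\|f\|_* .
\]
For $z\in[0,1]$, the matrix $z\widetilde A_i+v\widetilde B_i=z\widetilde P_i+(1-z)v\widetilde B_i$ is a convex combination of two contractions, so it is a contraction too. Thus $\|\widetilde N_1\cdots\widetilde N_n\one\|\le2^m$ for every term of~\eqref{eq:Hsum}. By~\eqref{eq:telescope},
\[
|F(v)|\le\frac{1+\beta}{1-\beta}\binom nm2^m\le2(2n)^m. \tag*{\qed}
\]

\begin{remark}[Mixing is needed]\label{rem:mixing}
Let $x=0^m1^{m+1}$ and $y=0^{m+1}1^m$. In the shorter run of each string, retain each bit independently with probability $1/2$. Independently, in the longer run, give each pattern with $s$ retained bits a probability proportional to $\max(m+1-s,1)$. Conditioned on all other decisions, every bit is then retained with probability in $[1/3,1/2]$.

With the weight $m+1-s$ instead, the longer run would lose one uniformly random bit and then keep each remaining bit with probability $1/2$. The two strings would then have identical trace distributions. The change of weight moves each distribution by at most $2^{-m}$ in total variation, so $2^{\Omega(n)}$ traces are needed to tell $x$ from $y$.
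\end{remark}

\section{Separating Strings by Chain Functions}\label{sec:separate}

In this section we prove Theorem~\ref{thm:separate}. The proof in Section~\ref{sec:mainproof} assumes two lemmas, which are established in Sections~\ref{sec:step} and~\ref{sec:additional}.

\subsection{Separation Preliminaries}

Extend $x$ and $y$ by zeros to infinite strings $\bx$ and $\by$, and let $t_*$ be the first position at which they differ. For a function $f$ on finite strings, define a sequence by $f^{\bx}(t)=f(\bx_1\cdots\bx_t)$ for $t\ge0$ and $f^{\bx}(t)=0$ for $t<0$. Define $f^{\by}$ in the same way. Then $f^{\bx}(t)=f^{\by}(t)$ for all $t<t_*$.

For a sequence $U$ on $\mathbb Z$, let $\nabla U(t)=U(t)-U(t-1)$. Iterating $\nabla(UV)(t)=\nabla U(t)\,V(t)+U(t-1)\nabla V(t)$ gives the following product rule. If $\|\nabla^\ell U\|_\infty\le a^\ell$ and $\|\nabla^\ell V\|\le b^\ell$ for $0\le\ell\le k$, then
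\begin{equation}\label{eq:leibniz}
\|\nabla^\ell(UV)\|\le(a+b)^\ell\qquad(0\le\ell\le k).
\end{equation}
Here $\|\cdot\|$ may be either the $\ell_1$ or the $\ell_\infty$ norm.

\paragraph{Windows.}
For $0<h\le1/2$ and an integer $k\ge8$, let $\psi_{h,k}$ be the mass function of a sum of $k$ independent geometric variables on $\{1,2,\dots\}$ with mean $1/h$. The mass function of one such variable has differences of $\ell_1$ norm $2h$, so
\begin{equation}\label{eq:smooth}
\|\nabla^\ell\psi_{h,k}\|_1\le(2h)^\ell\qquad(0\le\ell\le k).
\end{equation}
By Chebyshev's inequality, at least half of the mass lies in $[k/(2h),3k/(2h)]$. Hence there is an integer $a_0$ with
\begin{equation}\label{eq:mode}
\frac{k}{2h}\le a_0\le\frac{3k}{2h}\qquad\text{and}\qquad\psi_{h,k}(a_0)\ge\frac{h}{4k}.
\end{equation}
For real $\alpha$, the windowed Fourier coefficient at frequency $\alpha$ is
\[
(T^{h,k}_\alpha f)(w_1\cdots w_t)=\sum_{a=1}^t\psi_{h,k}(a)e^{i\alpha a}f(w_1\cdots w_{t-a}).
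\]
The operator $T_\alpha^{h,k}$ does not increase the supremum norm. It equals $(he^{i\alpha}E_z)^k$ with $z=(1-h)e^{i\alpha}$.

\begin{definition}\label{def:witness}
A real function $f$ on finite strings with $|f|\le1$ is an \emph{$(h,k)$-witness at time $t$} if the following hold.
\begin{enumerate}
\item[(i)] For $0\le\ell\le k$, both $\|\nabla^\ell f^{\bx}\|_\infty$ and $\|\nabla^\ell f^{\by}\|_\infty$ are at most $(9h)^\ell$.
\item[(ii)] We have $t_*\le t\le t_*+3k/h$ and $|f^{\bx}(t)-f^{\by}(t)|\ge e^{-k}$.
\end{enumerate}
\end{definition}

\subsection{Proof of Theorem~\ref{thm:separate} Concerning Chain Functions}\label{sec:mainproof}

The first lemma passes from one scale to the next. The new scale $1/h'$ enters only through a mild size condition.

\begin{lemma}\label{lem:step}
There is an absolute integer constant $C_0\ge15$ with the following property. Let $f$ be an $(h,k)$-witness, where $h\le1/2$ and $k\ge8$. Let $k'=C_0k$, and let $0<h'\le h/2$ satisfy $4k'/h'\le e^k$. Then there are $r\in\{2,3,4\}$ and $\alpha_1,\dots,\alpha_r\in[-h,h]$ such that the real or imaginary part of
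\[
\prod_{j=1}^rT^{h',k'}_{\alpha_j}f
\]
is an $(h',k')$-witness at some time $t'\ge k'/(2h')$.
\end{lemma}

The second lemma replaces complex weights by real ones.

\begin{lemma}\label{lem:real}
Let $K$ exceed a suitable absolute constant. Let $0<h\le1/2$, let $|\alpha|\le Kh$, and let $8\le k\le N$ be integers. Put $I=\lceil K^3N\rceil$. There is a linear operator $\widetilde T$ that increases cost by at most $2I$ and satisfies $\|\widetilde Tf-T^{h,k}_\alpha f\|_\infty\le e^{-2N}\|f\|_\infty$ for all bounded $f$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
The indicator of $x$ among strings of length $n$ is a chain function of order $n$. By increasing $C$, we may therefore assume that $n$ is large. Set
\[
J=\big\lceil\sqrt{\log n}\,\big\rceil,\qquad K=e^J,\qquad h_j=\tfrac12K^{-j},\qquad k_j=C_0^{\,j}\lceil10\log n\rceil\qquad(0\le j\le J).
\]
For large $n$ we have $n\le1/h_J\le n^2$ and $k_J\le n$. Hence $4k_{j+1}/h_{j+1}\le4n^3\le e^{k_j}$ for all $j<J$.

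Let $f_0(w)$ be the last letter of $w$, with value $0$ on the empty string. This is a chain function of order $1$, with $z_0=1$, $c_1(b)=b$, and $z_1=0$. It is an $(h_0,k_0)$-witness at time $t_*$. Applying Lemma~\ref{lem:step} repeatedly gives an $(h_j,k_j)$-witness $f_j$ for each $j\le J$. The time $t$ of the last witness satisfies $n\le t\le4n^3$.

Now repeat the construction of $f_1,\dots,f_J$ with the same frequencies, but replace each operator $T^{h_j,k_j}_\alpha$ by its approximation from Lemma~\ref{lem:real} with $N=k_J$. The lemma applies because $|\alpha|\le h_{j-1}=Kh_j$. Call the resulting functions $\widetilde f_j$, and put $\xi=e^{-2k_J}$ and $e_j=\|\widetilde f_j-f_j\|_\infty$.

If $e_j\le1/20$, then each of the at most four factors at the next step has error at most $e_j+2\xi$, and so $e_{j+1}\le5(e_j+2\xi)$. By induction,
\[
e_j\le15^j\xi\le k_Je^{-2k_J}\le e^{-k_J}/4 .
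\]
If $\widetilde f_j$ has cost at most $\Lambda_j$, then two rounds of Lemma~\ref{lem:product} show that $\widetilde f_{j+1}$ has cost at most $36(\Lambda_j+2I)$. Hence $\widetilde f_J$ has cost at most
\[
\Lambda_J=108^JI=e^{O(\sqrt{\log n})}.
\]

The values of $\widetilde f_J$ on $x0^{t-n}$ and $y0^{t-n}$ differ by at least $e^{-k_J}/2$. So for some chain function $\varphi$ of order $m\le\Lambda_J$, the values on these two strings differ by at least $e^{-k_J-\Lambda_J}/2$. It remains to remove the padding. By~\eqref{eq:matrix}, every $w\in\{0,1\}^n$ satisfies
\[
\varphi(w0^{t-n})=\sum_{l=0}^m\big(W(w_1)\cdots W(w_n)\big)_{0l}\,\big(W(0)^{t-n}\big)_{lm}.
\]
In each term, the first factor is a chain function of $w$ of order $l$, and the second is a constant in $[0,t^m]$. One of these $m+1$ chain functions therefore separates $x$ and $y$ by at least
\[
\frac{e^{-k_J-\Lambda_J}}{2(m+1)t^m}\ge\exp\big(-e^{O(\sqrt{\log n})}\big). \qedhere
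\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sec:step}

Let $f$ be an $(h,k)$-witness at time $t$. Write $\psi=\psi_{h',k'}$ and $T_\alpha=T_\alpha^{h',k'}$. Take $a_0$ from~\eqref{eq:mode} for this window, and set $t'=t+a_0$. Then $t'\ge k'/(2h')$ and $t_*\le t'\le t_*+3k'/h'$. Define
\[
U(\alpha)=(T_\alpha f)^{\bx}(t'),\qquad V(\alpha)=(T_\alpha f)^{\by}(t').
\]
Both have modulus at most $1$. Since $f$ is real, $U(-\alpha)=\overline{U(\alpha)}$, and likewise for $V$. Define also
\[
b(s)=(f^{\bx}-f^{\by})(t_*+s)\cdot\psi(t'-t_*-s),\qquad L(\zeta)=\sum_sb(s)\zeta^s .
\]
The sequence $b$ has finite support and vanishes for $s<0$, so $L$ is a polynomial. We have $|L|\le2$ on the closed unit disc, and
\[
|U(\alpha)-V(\alpha)|=|L(e^{-i\alpha})| .
\]

\subsubsection*{Finding an anchor}

We first locate a point near $1$ at which $L$ is not too small. By Definition~\ref{def:witness}(ii) and~\eqref{eq:mode},
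\[
|b(t-t_*)|\ge e^{-k}\cdot\frac{h'}{4k'}\ge e^{-2k}.
\]
Since $t-t_*\le3k/h$, Cauchy's estimate gives a point $\zeta_0$ with
\begin{equation}\label{eq:anchor}
|\zeta_0|=e^{-h}\qquad\text{and}\qquad|L(\zeta_0)|\ge e^{-5k}.
\end{equation}
By Definition~\ref{def:witness}(i), \eqref{eq:leibniz}, and~\eqref{eq:smooth}, we have $\|\nabla^kb\|_1\le2(9h+2h')^k\le2(10h)^k$. The generating function of $\nabla^kb$ is $(1-\zeta)^kL(\zeta)$. Hence $|1-\zeta_0|^k|L(\zeta_0)|\le2(10h)^k$, and~\eqref{eq:anchor} gives $|1-\zeta_0|\le2000h$.

\subsubsection*{Most frequencies are good}

For $\alpha\in[0,h]$, harmonic measure from $\zeta_0$ has density at $e^{-i\alpha}$ at least
\[
\frac{1-e^{-2h}}{2\pi(2001h)^2}\ge\frac{c_0}{h},\qquad\text{where } c_0=\frac1{2\pi\cdot2001^2}.
\]
Let $C_1=\lceil60/c_0\rceil$ and $\gamma=e^{-C_1k}$. Call $\alpha\in[0,h]$ \emph{good} if $|U(\alpha)-V(\alpha)|\ge\gamma$, and \emph{bad} otherwise. The bad frequencies have Lebesgue measure at most $h/10$. Indeed, otherwise their harmonic measure would be at least $c_0/10$, and~\eqref{eq:two} would give $|L(\zeta_0)|\le2\gamma^{c_0/10}\le2e^{-6k}$, contradicting~\eqref{eq:anchor}.

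\subsubsection*{Comparing phases}

Call a tuple $(\alpha_1,\dots,\alpha_r)$ \emph{admissible} if $r\in\{2,3,4\}$, each $|\alpha_j|\le h$, and $|\sum_j\alpha_j|\le h'$. We claim that some admissible tuple satisfies
\begin{equation}\label{eq:tuple}
\Big|\prod_jU(\alpha_j)-\prod_jV(\alpha_j)\Big|\ge\gamma^6 .
\end{equation}

Suppose not. If $\alpha$ is good, then one of $|U(\alpha)|$ and $|V(\alpha)|$ is at least $\gamma/2$. The pair $(\alpha,-\alpha)$ shows that their squares differ by less than $\gamma^6$, so $|U(\alpha)|\ge\gamma/3$. We may thus define $\Theta=V/U$ on the good frequencies and their negatives, and $\Theta(-\alpha)=\overline{\Theta(\alpha)}$. Every admissible tuple of such frequencies satisfies $|\prod_j\Theta(\alpha_j)-1|\le81\gamma^2$. In particular, $\Theta$ never vanishes.

For complex $w\ne0$, let $[w]$ be the modulus of the principal logarithm of $w$. Then $[ww']\le[w]+[w']$ and $[1/w]=[\overline w]=[w]$. Also $[w]\le2|w-1|$ when $|w-1|\le1/2$, and $|w-1|\le2[w]$ when $[w]\le1$. So these tuples satisfy
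\begin{equation}\label{eq:phase}
\Big[\prod_j\Theta(\alpha_j)\Big]\le162\gamma^2 .
\end{equation}

Fix a good frequency $d\in[0,h/2]$. Let $M=\lceil h/h'\rceil\le e^k$, and let $d_l=ld/M$ for $0\le l\le M$. For each $l$, choose $\beta_l\in[0,h/2]$ such that $\beta_l$ and $\beta_l+d_l$ are both good. This is possible because the excluded values have measure at most $h/5$. Set
\[
\chi_l=\Theta(\beta_l+d_l)\,\Theta(-\beta_l).
\]
We apply~\eqref{eq:phase} to three kinds of tuples.
\begin{itemize}
\item The pair $(\beta_0,-\beta_0)$ gives $[\chi_0]\le162\gamma^2$.
\item The quadruple $(\beta_{l+1}+d_{l+1},\,-\beta_{l+1},\,-\beta_l-d_l,\,\beta_l)$ has sum $d/M\le h'$. It gives $[\chi_{l+1}\overline{\chi_l}]\le162\gamma^2$, and so $[\chi_{l+1}]\le[\chi_l]+162\gamma^2$.
\item The triple $(\beta_M+d,\,-\beta_M,\,-d)$ gives $[\Theta(d)]\le[\chi_M]+162\gamma^2$.
\end{itemize}
Adding these bounds, $[\Theta(d)]\le162(M+2)\gamma^2<\gamma/2$. But then $|U(d)-V(d)|\le|\Theta(d)-1|<\gamma$, although $d$ is good. This proves the claim.

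\subsubsection*{Completing the proof of Lemma~\ref{lem:step}}

Set $C_0=7C_1$. Take an admissible tuple satisfying~\eqref{eq:tuple}, and let $Q=\prod_jT_{\alpha_j}f$. Then $|Q|\le1$. Either the real or the imaginary part of $Q$ has values at time $t'$ that differ by at least $\gamma^6/2\ge e^{-k'}$. This is condition (ii) of Definition~\ref{def:witness}.

For condition (i), let $\sigma=\sum_j\alpha_j$. For every $u\in\mathbb Z$,
\[
Q^{\bx}(u)=e^{i\sigma u}\prod_{j=1}^r\sum_{s}\psi(u-s)\,e^{-i\alpha_js}f^{\bx}(s).
\]
For $\ell\le k'$, the $\ell$-th differences of the first factor are at most $|\sigma|^\ell\le(h')^\ell$ in modulus. By~\eqref{eq:smooth}, those of each other factor are at most $(2h')^\ell$. Now~\eqref{eq:leibniz} gives $\|\nabla^\ell Q^{\bx}\|_\infty\le(9h')^\ell$. The same holds for $\by$, and the bound passes to real and imaginary parts. \qed

\subsection{Additional Proofs for Separating Strings}\label{sec:additional}

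\begin{proof}[Proof of Lemma~\ref{lem:real}]
We expand $E_z$, where $z=(1-h)e^{i\alpha}$, around a real weight. Let $g=\min(1,K^2h)$ and $s=1-g$, so that $K^{-2}\le h/g\le1/2$. We have
\[
|z-s|^2=(g-h)^2+2(1-h)s(1-\cos\alpha)\le(g-h)^2+s\alpha^2 .
\]
Moreover $s\alpha^2\le gh$, because either $s=0$ or $\alpha^2\le K^2h^2=gh$. Hence $|z-s|^2\le g^2-gh/2$, and so
\[
|z-s|\le\rho g,\qquad\text{where }\rho=1-\frac1{4K^2}.
\]

The operator $E_z$ is convolution with the sequence whose generating function is $\zeta/(1-z\zeta)$. It follows that $E_z=\sum_{j\ge0}(z-s)^jE_s^{\,j+1}$, where the sum is finite on each string. Therefore
\[
T^{h,k}_\alpha=(he^{i\alpha})^k\sum_{j\ge0}\binom{k+j-1}{j}(z-s)^jE_s^{\,k+j}.
\]
Let $\widetilde T$ consist of the terms with $j\le I$. The operator $E_s$ has norm at most $1/g$ with respect to the supremum norm. So the omitted terms have total norm at most
\[
\sum_{j>I}\binom{k+j-1}{j}\rho^j\le\rho^{I/2}(1-\sqrt\rho)^{-k}\le e^{-I/(8K^2)}(8K^2)^k\le e^{-2N},
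\]
provided that $K$ is large.

Finally, $s\in[0,1]$, so $E_s^{\,k+j}$ maps chain functions to chain functions, and for $j\le I$ it raises their order by at most $k+I\le2I$. The absolute values of the coefficients of $\widetilde T$ sum to at most $(1-\rho)^{-k}=(4K^2)^k\le e^I$. Thus $\widetilde T$ increases cost by at most $2I$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that $\exp(n^{o(1)})$ traces determine a string even when its deletion probabilities are arbitrary, unknown, and dependent on the string, as long as they stay bounded away from $1$. The same is true for mixing channels with memory. The statistics we use do not depend on the channel, because they are extrapolated to a point where no bits are deleted.

\subsection{Future Directions}

\begin{enumerate}
\item \textbf{Quasipolynomial bounds.} Do $\exp((\log n)^{O(1)})$ traces suffice in the independent model? This would follow if Theorem~\ref{thm:separate} held with polylogarithmic $\Lambda$. We do not know whether $e^{O(\sqrt{\log n})}$ is optimal there.
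\item \textbf{Running time.} Algorithm~\ref{alg:main} searches over all strings and channels. Can the string be recovered in time $\exp(n^{o(1)})$?
\item \textbf{Insertions and substitutions.} With these errors, the limit $v\to0$ no longer returns the string itself. Is there an anchor that handles unknown, position-dependent rates of all three kinds?
\end{enumerate}

\end{document}
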